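# The 3d-Ising model near criticality: a polynomial bound on the correlation length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest neighbour Ising model on $\mathbb Z^d$, $d\ge3$, at inverse temperature $\beta_c+\varepsilon$. We prove that the correlation length and the susceptibility of the plus phase are bounded by a power of $1/\varepsilon$, and that a slab of thickness of order $\varepsilon^{-14}$ is already ordered. As a consequence, block coarse graining and surface order large deviation estimates hold for the FK-representation in all boxes whose side exceeds a power of $1/\varepsilon$.

*Keywords:* criticality, correlation length, coarse graining, large deviations.

## 1. Introduction

How large must a box be before an Ising model slightly below its critical temperature looks ordered? This paper gives a polynomial answer in dimensions three and higher.

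At a fixed temperature the ordered phase is well understood. Pisztora's coarse graining [27] describes the FK clusters in a large box, and the Wulff construction for $d\ge3$ is built on it [4, 10]. It requires long range order in a thick slab with free boundary conditions, which Bodineau [5] established for every $\beta>\beta_c$; see also [28]. From there, Duminil-Copin, Goswami and Raoufi [13] proved that truncated correlations decay exponentially. Supercritical sharpness for double random currents was obtained recently in [21]. To our knowledge, none of these works gives a polynomial dependence of the slab thickness, or of the decay rate, on $\beta-\beta_c$.

Cerf and Messikh [8] asked what remains of coarse graining when the temperature approaches the critical point while the box grows. They settled the case $d=2$ for boxes of side at least $(p-p_c)^{-a}$, $a>5$, and obtained the near-critical Wulff crystal in [9]. Their proofs use planar duality and the exact solution, and they observe that the corresponding input is missing in higher dimensions.

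Since then, the exponent of the correlation length has been determined for $d\ge4$ and $\beta\le\beta_c$, with or without a field [16, 26]. For $d=3$, a recent preprint obtains polynomial one-arm decay at $\beta_c$ [29]. We know of no polynomial bound on the correlation length in the ordered phase of the three dimensional model. For comparison, the bound of [14] for Bernoulli percolation is $\exp(C|p-p_c|^{-2})$.

We prove such a bound, together with counterparts for $d\ge3$ of the three theorems of [8]. The only information we need about the critical point is given by the classical mean-field lower bounds. We use neither reflection positivity nor the results of [5, 13].

### 1.1. Statement of the main results

Throughout, $d\ge3$, $|x|$ is the supremum norm and $\Lambda_n=\{x\in\mathbb Z^d:|x|\le n\}$. We write $\langle\cdot\rangle^+_{\beta,h}$ for the plus state in a field $h$, and omit $h$ when it vanishes. We set $\theta(\beta)=\langle\sigma_0\rangle_\beta^+$ and $\langle f;g\rangle=\langle fg\rangle-\langle f\rangle\langle g\rangle$.

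**Theorem 1.** *There exist $a,\varepsilon_0>0$, depending only on $d$, such that for $0<\varepsilon\le\varepsilon_0$, $\beta\ge\beta_c+\varepsilon$ and $h\ge0$,*
$$
\forall x\in\mathbb Z^d\qquad 0\le\langle\sigma_0;\sigma_x\rangle^+_{\beta,h}\le\exp(-\varepsilon^a|x|),
$$
*and $\sum_x\langle\sigma_0;\sigma_x\rangle^+_{\beta,h}\le\varepsilon^{-a}$.*

Thus the correlation length and the susceptibility diverge at most polynomially as $\beta\downarrow\beta_c$. In other words, the low temperature exponents $\nu'$ and $\gamma'$, defined as upper limits, are finite in dimension three.

The proof goes through a quantitative form of Bodineau's theorem. Let $\beta_c(k)$ be the critical point of the slab $\mathbb Z^2\times\{-k,\dots,k\}^{d-2}$.

**Theorem 2.** *There exists $C=C(d)$ such that, for all $k\ge1$,*
$$
\beta_c\le\beta_c(k)\le\beta_c+Ck^{-1/14}.
$$

We turn to the FK-representation. Let $\mathcal{FK}(\beta,V)$ be the set of FK-measures on $V$ with $q=2$, $p=1-e^{-2\beta}$ and an arbitrary partially wired boundary condition. For $M\le n$, let $\mathcal R(n,M)$ be the event that both of the following hold:

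- every translate of $\Lambda_M$ contained in $\Lambda_n$ is crossed, in each of the $d$ directions, by an open path contained in it;
- any two open paths in $\Lambda_n$ of diameter at least $M$ are connected in $\Lambda_{2n}$.

**Theorem 3.** *There exist $a,\varepsilon_0>0$, depending only on $d$, such that if $0<\varepsilon\le\varepsilon_0$, $n\ge2$ and $\varepsilon^{-a}\log n\le M\le n$, then*
$$
\forall\Phi\in\mathcal{FK}(\beta_c+\varepsilon,\Lambda_{2n})\qquad \log\Phi[\mathcal R(n,M)^c]\le-\varepsilon^aM.
$$

Finally we consider the density of the large cluster. Since $\theta$ vanishes at $\beta_c$, deviations are measured relative to $\theta$. For $0<\delta<1$, define
$$
\begin{aligned}
\mathcal V(n,\delta)&=\{\text{some cluster of }\Lambda_{2n}\text{ has at least }(1-\delta)\theta|\Lambda_n|\text{ sites in }\Lambda_n\},\\
\mathcal W(n,\delta)&=\{\text{at most }(1+\delta)\theta|\Lambda_n|\text{ sites of }\Lambda_n\text{ are connected to }\partial\Lambda_{2n}\}.
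\end{aligned}
$$

**Theorem 4.** *There exist $a=a(d)$ and $\varepsilon_0=\varepsilon_0(d,\delta)>0$ such that, if $0<\varepsilon\le\varepsilon_0$, $n\ge\varepsilon^{-a}$ and $\Phi\in\mathcal{FK}(\beta_c+\varepsilon,\Lambda_{2n})$, then*
$$
\log\Phi[\mathcal V(n,\delta)^c]\le-\varepsilon^an^{d-1},\qquad \log\Phi[\mathcal W(n,\delta)^c]\le-\varepsilon^an^{d}.
$$

The powers of $n$ are those of the fixed temperature theory. The powers of $\varepsilon$ are far from optimal: for $d=3$ the correlation length is expected to be of order $\varepsilon^{-0.63\ldots}$. We do not obtain the sharp constant in the surface order deviations, nor the limit of the Wulff shape.

### 1.2. Organisation of the paper

Section 2 collects notation and known facts.

In section 3 we prove long range order in slabs of polynomial thickness. The main step shows that the order created by a weak magnetic field survives the removal of the field, at the price of a small increase of $\beta$. This is a finite volume, quantitative version of an argument of Lebowitz [23]. We sum his inequality along paths, as Lebowitz and Pfister [24] did for the surface tension.

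In section 4 we prove exponential decay. As in [13], the task is to show that random currents create certain connections. Finite energy modifications of a block would cost an exponential of its volume. We replace them by a positivity argument, Lemma 11, whose cost is polynomial.

The theorems are proved in section 5. Appendix A contains an estimate at the critical point.

## 2. Preliminaries

The constants $c,C>0$ and the exponent $b$ depend only on $d$ and may change from line to line. The parameter $\varepsilon$ is always small enough, and $t=\lceil1/\varepsilon\rceil$. A *cube of side $s$* is a translate of $\{0,\dots,s-1\}^d$.

### 2.1. The FK-representation

For $V\subset\mathbb Z^d$ finite and $h\in[0,\infty)^V$, let $\langle\cdot\rangle_{V,\beta,h}$ be the measure on $\{\pm1\}^V$ with weight
$$
\exp\Big(\beta\sum_{uv\in E(V)}\sigma_u\sigma_v+\sum_{u\in V}h_u\sigma_u\Big),
$$
and let $Z_{V,\beta,h}$ be its partition function. The plus measure $\langle\cdot\rangle^+_{V,\beta,h}$ is obtained by adding to $h_u$ the amount $\beta$ for each neighbour of $u$ outside $V$. We write $\sigma_A=\prod_{x\in A}\sigma_x$ and
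$$
G_{V,\beta}(x,y)=\langle\sigma_x\sigma_y\rangle_{V,\beta},\qquad \bar G_{V,\beta}(Q)=\frac1{|Q|^2}\sum_{x,y\in Q}G_{V,\beta}(x,y).
$$
The index $\beta$ is dropped when it is clear.

Let $\Phi^f_V$ and $\Phi^w_V$ be the free and wired FK-measures. We use the following facts from [20]. Given the edges outside a subgraph, the law of the edges inside lies stochastically between the free and wired measures of that subgraph. These measures increase with $\beta$. Moreover $G_V(x,y)=\Phi^f_V[x\leftrightarrow y]$, and
$$
\theta_r:=\Phi^w_{\Lambda_r}[0\leftrightarrow\partial\Lambda_r]=\langle\sigma_0\rangle^+_{\Lambda_{r-1}}
$$
decreases to $\theta$. For $R\ge r$ we also set $\theta_{r,R}=\Phi^f_{\Lambda_R}[0\leftrightarrow\partial\Lambda_r]$. A site $v$ is *$r$-long* if $v\leftrightarrow v+\partial\Lambda_r$.

**Lemma 5.** *Let $R\ge r$, let $B$ be a cube of side $s\ge3R$, and let $\Phi$ be an FK-measure on a set containing $B+\Lambda_R$. For $u>0$, the proportion of $r$-long sites in $B$ lies in $[\theta_{r,R}-u,\theta_r+u]$, except with probability at most*
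$$
2(3R)^d\exp\big(-2u^2\lfloor s/3R\rfloor^d\big).
$$

*Proof.* Split $B$ into residue classes modulo $3R$. Each class has at least $\lfloor s/3R\rfloor^d$ sites, and the boxes $v+\Lambda_R$ around them are disjoint. Reveal these boxes one at a time. The conditional probability that $v$ is $r$-long always lies between $\theta_{r,R}$ and $\theta_r$. Apply Hoeffding's inequality [22] to each class and take a union bound. ∎

### 2.2. Correlation inequalities

Griffiths' inequalities state that $\langle\sigma_A\rangle\ge0$ and $\langle\sigma_A\sigma_B\rangle\ge\langle\sigma_A\rangle\langle\sigma_B\rangle$. Hence correlations increase with the couplings and the fields, and $G_V(x,z)\ge G_V(x,y)G_V(y,z)$. We use these facts without comment.

The GHS inequality [19] states that the truncated three-point function is nonpositive in nonnegative fields. Thus $\langle\sigma_x;\sigma_y\rangle$ decreases when the fields increase. For a constant field $h>0$, the concavity of $h\mapsto\langle\sigma_x\rangle_{V,\beta,h}$ gives
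$$
h\sum_{y\in V}\langle\sigma_x;\sigma_y\rangle_{V,\beta,h}\le1.\tag{1}
$$

The Simon–Lieb inequality, in the form of [17], states that for $S\subset V$, $x\in S$ and $y\in V\setminus S$,
$$
G_{V,\beta}(x,y)\le\beta\sum_{u\in S,\ v\in V\setminus S,\ u\sim v}G_{S,\beta}(x,u)\,G_{V,\beta}(v,y).\tag{2}
$$

Finally, write $\langle\cdot\rangle_h=\langle\cdot\rangle_{V,\beta,h}$. Lebowitz's inequality [23] reads
$$
\langle\sigma_A\sigma_B\rangle_h-\langle\sigma_A\sigma_B\rangle_0\ \ge\ \big|\langle\sigma_A\rangle_h\langle\sigma_B\rangle_0-\langle\sigma_A\rangle_0\langle\sigma_B\rangle_h\big|.\tag{3}
$$
To see this, take $\sigma,\sigma'$ independent with these two laws. Given the products $\sigma_x\sigma'_x$, the law of $\sigma$ is ferromagnetic. Therefore $(\sigma_A\sigma_B-\sigma'_A\sigma'_B)(1\pm\sigma_B\sigma'_B)$ has nonnegative mean, which is (3).

### 2.3. Random currents

Fix $N$. Let $\Gamma$ be the graph obtained from $\mathbb Z^d$ by identifying all sites outside $\Lambda_N$ to one vertex $\mathfrak g$ and deleting loops. For a subgraph $D\ni\mathfrak g$, let $\langle\cdot\rangle_D$ be the Ising measure on $D$ at inverse temperature $\beta$ with $\sigma_{\mathfrak g}=1$. Thus $\langle\cdot\rangle_\Gamma=\langle\cdot\rangle^+_{\Lambda_N,\beta}$.

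A current on $D$ is a map $\mathbf n:E(D)\to\mathbb N$, with weight $\prod_e\beta^{\mathbf n_e}/\mathbf n_e!$. Its sources are the vertices other than $\mathfrak g$ at which the sum of $\mathbf n$ over the incident edges is odd. Let $\mathbf P^A_D$ be the normalised measure on currents with source set $A$. Connections are made of edges where the current is positive.

The switching lemma [1, 3, 19] yields two identities. The first is
$$
\langle\sigma_x;\sigma_y\rangle_\Gamma=\langle\sigma_x\sigma_y\rangle_\Gamma\ \mathbf P_\Gamma^{\{x,y\}}\otimes\mathbf P_\Gamma^\emptyset\big[x\nleftrightarrow\mathfrak g\text{ in }\mathbf n_1+\mathbf n_2\big].\tag{4}
$$
The second, for $A\subset D\setminus\{\mathfrak g\}$, is
$$
\langle\sigma_A\rangle_D\langle\sigma_A\rangle_\Gamma=\mathbf P_D^\emptyset\otimes\mathbf P_\Gamma^\emptyset[\mathcal F_A].\tag{5}
$$
Here $\mathcal F_A$ is the event that every cluster of $(\mathbf n_1+\mathbf n_2)|_D$ not containing $\mathfrak g$ contains an even number of points of $A$.

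### 2.4. Preliminary results on criticality

We need two facts from [2, 17]. First,
$$
\theta(\beta_c+\varepsilon)\ge c\sqrt\varepsilon.\tag{6}
$$
Second, for every finite set $S\ni0$,
$$
\beta_c\sum_{u\in S,\ v\notin S,\ u\sim v}G_{S,\beta_c}(0,u)\ge1.\tag{7}
$$
The next lemma follows from (7). It is the Ising version of a lemma of Cerf [7], and we prove it in Appendix A.

**Lemma 6.** *Let $\beta\ge\beta_c$ and $k\ge1$.*

*(i) Each face of $\Lambda_k$ contains a site $u$ with $G_{\Lambda_k}(0,u)\ge ck^{1-d}$.*

*(ii) For every $x\in\Lambda_k$, we have $G_{\Lambda_{2k}}(0,x)\ge ck^{-2d(d-1)}$.*

## 3. Long range order near criticality

### 3.1. Removing a magnetic field

**Lemma 7.** *Let $\Lambda$ be a cube, let $h\ge0$ be a field on $\Lambda$, and put $H=\sum_uh_u$. Let $Q_1,\dots,Q_m\subset\Lambda$ be disjoint cubes of side $s$. Suppose that $\langle\sigma_x\rangle_{\Lambda,\beta_0,h}\ge\mu>0$ for all $x$ in these cubes. Then for every $\eta>0$, one of them, say $Q$, satisfies*
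$$
\bar G_{\Lambda,\beta_0+\eta}(Q)\ge\mu^2-\frac{H}{m\,\eta\,\mu^2s^{d-1}}.
$$

*Proof.* The function $\beta\mapsto\log(Z_{\Lambda,\beta,h}/Z_{\Lambda,\beta,0})$ takes its values in $[0,H]$. Its derivative is $\sum_{e\in E(\Lambda)}\psi_e$, where
$$
\psi_{uv}=\langle\sigma_u\sigma_v\rangle_{\Lambda,\beta,h}-\langle\sigma_u\sigma_v\rangle_{\Lambda,\beta,0}\ge0.
$$
By the mean value theorem there is $\beta\in[\beta_0,\beta_0+\eta]$ at which this derivative is at most $H/\eta$. Fix this $\beta$, and choose a cube $Q$ with $\sum_{e\in E(Q)}\psi_e\le H/(m\eta)$.

Fix $x\in Q$ and let $\rho(u)=\langle\sigma_x\sigma_u\rangle_0/\langle\sigma_x\sigma_u\rangle_h$. Then $\rho(x)=1$, and the denominator is at least $\mu^2$ for $u\in Q$. Apply (3) with $\sigma_A=\sigma_x\sigma_u$ and $\sigma_B=\sigma_x\sigma_v$. For every edge $uv$ of $Q$ we obtain
$$
\psi_{uv}\ge\mu^4|\rho(u)-\rho(v)|.
$$
For $y\in Q$, let $\pi(x,y)$ be the path from $x$ to $y$ which adjusts the coordinates one after the other. Summing along it gives
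$$
G_{\Lambda,\beta}(x,y)\ge\mu^2\rho(y)\ge\mu^2-\mu^{-2}\sum_{e\in\pi(x,y)}\psi_e.
$$
An edge lies on at most $s^{d+1}$ of the $s^{2d}$ paths $\pi(x,y)$. Average over $x,y$ and use the monotonicity of $G$ in $\beta$. ∎

**Corollary 8.** *Suppose that $s$ divides $R$, that $\beta_0\le\beta_c+1$ and that $0<\mu\le\theta_R(\beta_0)$. For every $\eta>0$, a cube $\Lambda$ of side $R$ contains a cube $Q$ of side $s$ with*
$$
\bar G_{\Lambda,\beta_0+\eta}(Q)\ge\mu^2\Big(1-\frac{Cs}{R\,\eta\,\mu^4}\Big).
$$

*Proof.* Let $h$ be the field which produces the plus boundary condition at $\beta_0$, so that $H=2d\beta_0R^{d-1}$. For $x\in\Lambda$ we have $\Lambda\subset x+\Lambda_{R-1}$, hence $\langle\sigma_x\rangle^+_{\Lambda,\beta_0}\ge\mu$. Apply Lemma 7 to the partition of $\Lambda$ into $m=(R/s)^d$ cubes. ∎

### 3.2. Good blocks

Set $L=3t^{14}$ and $\kappa=10^{-4}$. For $z\in\mathbb Z^d$, let $B(z)=Lz+\{0,\dots,L-1\}^d$. Let $B'(z)$ and $B''(z)$ be the unions of the blocks $B(z')$ with $|z'-z|\le1$ and $|z'-z|\le2$ respectively.

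**Proposition 9.** *There exist $\beta_1\le\beta_c+\varepsilon$, $\mu\ge c\sqrt\varepsilon$ and events "$z$ is good", depending only on the edges of $B''(z)$, with the following properties.*

*(i) If $z$ is good, a distinguished cluster $\mathcal C(z)$ of $B''(z)$ has at least $\frac34\mu L^d$ sites in $B(z)$.*

*(ii) If $z$ and $z'$ are neighbours and both are good, then $\mathcal C(z)\cap\mathcal C(z')\ne\emptyset$.*

*(iii) If $\Phi\in\mathcal{FK}(\beta_1,V)$ and $B''(z)\subset V$ for all $z$ in a set $Z$, then $\Phi[\text{no site of }Z\text{ is good}]\le\kappa^{|Z|}$.*

*Proof.* Define $\delta=\delta(d)$ by $12\sqrt\delta=\kappa^{5^d}$, and put $s=t^7$ and $r=t^{12}$.

*Choice of the temperature.* Cut $[\beta_c+\varepsilon/2,\beta_c+\varepsilon]$ into $t$ equal intervals. On this range $\theta_r$ is nondecreasing and, by (6), lies in $[c\sqrt\varepsilon,1]$. Hence one of the intervals, say $[\beta_0,\beta_1]$, satisfies
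$$
\theta_r(\beta_1)\le(1+\delta)\mu,\qquad\text{where }\mu=\theta_r(\beta_0).\tag{8}
$$
Let $\eta=(\beta_1-\beta_0)/2$. We have $\mu^2\ge c/t$ and $\eta\ge c/t^2$.

*A very weak field magnetizes a free box.* Since $s/(r\eta\mu^4)\le C/t$, Corollary 8 provides a cube $\Lambda$ of side $r$ and a cube $Q\subset\Lambda$ of side $s$ with $\bar G_{\Lambda,\beta_0+\eta}(Q)\ge(1-\delta)\mu^2$. Put the constant field $h=(\delta\mu^2s^d)^{-1}$ on $\Lambda$. The field increases two-point functions, so by (1),
$$
\Big(\frac1{|Q|}\sum_{x\in Q}\langle\sigma_x\rangle_{\Lambda,\beta_0+\eta,h}\Big)^2\ge\bar G_{\Lambda,\beta_0+\eta}(Q)-\frac1{hs^d}\ge(1-2\delta)\mu^2.
$$
Thus some $x\in Q$ has magnetization at least $(1-2\delta)\mu$. As $\Lambda\subset x+\Lambda_r$, we conclude that
$$
\langle\sigma_0\rangle_{\Lambda_r,\beta_0+\eta,h}\ge(1-2\delta)\mu.\tag{9}
$$

*Removal of the field.* Put the same constant field on $B''=B''(z)$. By (9), every site of $B'=B'(z)$ has magnetization at least $(1-2\delta)\mu$ at inverse temperature $\beta_0+\eta$. Apply Lemma 7 with the single cube $B'$ and $H=h(5L)^d$. The error term, divided by $\mu^2$, is at most
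$$
\frac{ChL}{\eta\mu^4}=\frac{CL}{\delta\eta\mu^6s^d}\le Ct^{19-7d}\le\delta.
$$
Therefore
$$
\bar G_{B'',\beta_1}(B')\ge(1-5\delta)\mu^2.\tag{10}
$$

*A dominant cluster.* From now on we work at $\beta_1$. As in [27], we glue clusters by comparing their densities. Put $\mu_+=(1+2\delta)\mu$. Let $\mathcal D$ be the event that each of the $3^d$ blocks of $B'$ contains at most $\mu_+L^d$ sites which are $r$-long. We apply Lemma 5 with $R=r$ and $u=\delta\mu$, noting that $L/3r=t^2$. By (8), for every boundary condition on $B''$,
$$
\Phi[\mathcal D^c]\le Cr^d\exp(-2\delta^2\mu^2t^{2d})\le\delta\mu^2.\tag{11}
$$

For a cluster $\mathcal C$ of $B''$, let $y_{\mathcal C}=|\mathcal C\cap B'|/|B'|$, and let $Y=\max_{\mathcal C}y_{\mathcal C}$. The left side of (10) is the mean of $\sum_{\mathcal C}y_{\mathcal C}^2$ under $\Phi^f_{B''}$. The clusters with at most $(2r+1)^d$ sites contribute at most $(2r+1)^d/|B'|\le\delta\mu^2$ to this sum. In the other clusters, all sites of $B'$ are $r$-long. On $\mathcal D$ these clusters therefore contribute at most $\mu_+\min(Y,\mu_+)$. Since the sum never exceeds $1$, (10) and (11) give
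$$
\mu_+\,\Phi^f_{B''}[\min(Y,\mu_+)]\ge(1-7\delta)\mu^2.
$$
Hence the nonnegative variable $\mu_+-\min(Y,\mu_+)$ has mean at most $11\delta\mu$. By Markov's inequality,
$$
\Phi^f_{B''}\big[Y<(1-\sqrt\delta)\mu\big]\le11\sqrt\delta.\tag{12}
$$
The variable $Y$ is increasing, so (12) holds for every boundary condition.

*Conclusion.* Call $z$ good if $\mathcal D$ occurs and $Y\ge(1-\sqrt\delta)\mu$. Let $\mathcal C(z)$ be a cluster achieving $Y$. It has more than $(2r+1)^d$ sites, so its sites in $B'$ are $r$-long. In each block of $B'$ it therefore has at least
$$
\big(3^d(1-\sqrt\delta)-(3^d-1)(1+2\delta)\big)\mu L^d\ge\tfrac34\mu L^d
$$
sites. This proves (i).

If $z$ and $z'$ are good neighbours, then $\mathcal C(z)$ and $\mathcal C(z')$ each contain at least $\frac34\mu L^d$ of the $r$-long sites of $B(z)$. There are fewer than $\frac32\mu L^d$ such sites, and (ii) follows.

Finally, by (11) and (12), the site $z$ fails to be good with probability at most $12\sqrt\delta=\kappa^{5^d}$, given any configuration outside $B''(z)$. Some residue class modulo $5$ contains at least $5^{-d}|Z|$ sites of $Z$, and their boxes $B''$ are disjoint. This proves (iii). ∎

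### 3.3. Order in plates

We now restrict the renormalised sites to a plane spanned by two coordinate directions. We assume that the boxes $B''(z)$ involved lie in the domain of the measure. Property (iii) gives the two usual Peierls estimates.

First, suppose that a rectangle of $k_1\times k_2$ sites is not crossed in the first direction by a path of good sites. Then it is crossed in the second direction by a $*$-connected path of bad sites. Hence
$$
\Phi[\text{no good crossing in the first direction}]\le k_1(8\kappa)^{k_2}\le k_1e^{-k_2}.\tag{13}
$$

Second, suppose that two sites $z,z'$ of a square are not joined in the square by a path of good sites. Then they are separated by a $*$-connected set of bad sites, which may contain one of them. Either the bounding rectangle of this set contains $z$ or $z'$, or it joins two opposite sides of the square. In both cases, if the set has $j$ sites, it lies within distance $j$ of $z$ or $z'$. Hence
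$$
\Phi[z\text{ and }z'\text{ are not joined}]\le\sum_{j\ge1}2(2j+1)^2(64\kappa)^j\le\tfrac12.\tag{14}
$$

Set
$$
K=3L=9t^{14}.
$$
A *square* of $\mathbb Z^d$ is an image of $\{0,\dots,n\}^2\times\{0\}^{d-2}$, for some $n\ge0$, under a symmetry of the lattice.

**Proposition 10.** *Let $\beta\ge\beta_c+\varepsilon$. For every square $\Sigma$ and all $x,y\in\Sigma$,*
$$
G_{\Sigma+\Lambda_K,\beta}(x,y)\ge\varepsilon^b.
$$

*Proof.* We may assume that $\Sigma=\{0,\dots,n\}^2\times\{0\}^{d-2}$. Put $V=\Sigma+\Lambda_K$. The blocks meeting $\Sigma$ are indexed by a square, and their boxes $B''$ lie in $V$. Let $x\in B(z)$ and $y\in B(z')$.

By (14) and Proposition 9, with $\Phi^f_V$-probability at least $1/2$ at $\beta_1$, a single cluster has at least $\frac34\mu L^d$ sites in each of $B(z)$ and $B(z')$. Hence some $x'\in B(z)$ and $y'\in B(z')$ satisfy $G_{V,\beta}(x',y')\ge\mu^2/4$. By Lemma 6(ii), $G_{V,\beta}(x,x')$ and $G_{V,\beta}(y',y)$ are at least $cL^{-2d(d-1)}$. Multiply the three bounds. ∎

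## 4. Control of the boundary conditions near criticality

### 4.1. Connections to the boundary in a double current

We use the notation of section 2.3. Identity (5) expresses the correlations of the product of two independent Ising configurations in terms of current clusters. This relation is studied in [15], and the product field is used in [18] to locate the cluster of $\mathfrak g$. The next lemma says that the sites $u_1,\dots,u_k$ have essentially independent chances of belonging to this cluster, as soon as they are magnetized by edge-disjoint subgraphs.

**Lemma 11.** *Let $D\subset\Gamma$, and let $T_1,\dots,T_k$ be edge-disjoint subgraphs of $D$, all containing $\mathfrak g$. Let $u_j\in T_j$ be vertices, distinct unless equal to $\mathfrak g$. Suppose that $\langle\sigma_{u_j}\rangle_{T_j}^2\ge\lambda$ for all $j$, where $0<\lambda<1$. Let $\mathcal N$ be the number of indices $j$ such that $u_j\leftrightarrow\mathfrak g$ in $(\mathbf n_1+\mathbf n_2)|_D$. Then*
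$$
\mathbf E_D^\emptyset\otimes\mathbf E_\Gamma^\emptyset\big[(1-\lambda)^{\mathcal N}\big]\le(1-\lambda^2)^k.
$$

*Proof.* Let $\sigma$ and $\sigma'$ be independent, with laws $\langle\cdot\rangle_D$ and $\langle\cdot\rangle_\Gamma$, and write $\mathbb E$ for their joint expectation. Put
$$
\tau_j=\sigma_{u_j}\sigma'_{u_j},\qquad F=\prod_{j=1}^k(1-\lambda\tau_j).
$$
Expand the product and use (5). If $k(\mathcal C)$ denotes the number of the $u_j$ in a cluster $\mathcal C$ of $(\mathbf n_1+\mathbf n_2)|_D$, we obtain
$$
\mathbb E[F]=\mathbf E_D^\emptyset\otimes\mathbf E_\Gamma^\emptyset\Big[(1-\lambda)^{\mathcal N}\prod_{\mathcal C\not\ni\mathfrak g}\frac{(1+\lambda)^{k(\mathcal C)}+(1-\lambda)^{k(\mathcal C)}}2\Big].
$$
Each factor of the product is at least $1$. It is thus enough to show that $\mathbb E[F]\le(1-\lambda^2)^k$.

Say that a function of $(\sigma,\sigma')$ is *of positive type* if its coefficients in the basis $\sigma_A\sigma'_B$ are all nonnegative. This property is stable under products, and the edge weights $e^{\beta\sigma_u\sigma_v}$ and $e^{\beta\sigma'_u\sigma'_v}$ have it. We claim that so does
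$$
f_j=(1-\lambda\tau_j)\exp\Big(\beta\sum_{uv\in E(T_j)}(\sigma_u\sigma_v+\sigma'_u\sigma'_v)\Big).
$$
The coefficient of $\sigma_A\sigma'_B$ in $f_j$ vanishes unless $A,B\subset T_j$. In that case it is a positive multiple of
$$
\langle\sigma_A\rangle_{T_j}\langle\sigma_B\rangle_{T_j}-\lambda\langle\sigma_A\sigma_{u_j}\rangle_{T_j}\langle\sigma_B\sigma_{u_j}\rangle_{T_j}.
$$
By Griffiths' inequality, $\langle\sigma_A\rangle_{T_j}\ge\langle\sigma_A\sigma_{u_j}\rangle_{T_j}\langle\sigma_{u_j}\rangle_{T_j}$, and the same holds for $B$. Since $\langle\sigma_{u_j}\rangle^2_{T_j}\ge\lambda$, the claim follows.

The $T_j$ are edge-disjoint. Hence $F$ times the Boltzmann weight of $(\sigma,\sigma')$ equals $f_1\cdots f_k$ times the remaining edge weights, and is of positive type. It follows that $\mathbb E[F\prod_{j\in S}\tau_j]\ge0$ for every $S\subset\{1,\dots,k\}$. Therefore
$$
(1-\lambda^2)^k=\mathbb E\Big[F\prod_{j=1}^k(1+\lambda\tau_j)\Big]\ge\mathbb E[F].\qquad∎
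$$

### 4.2. Decay of truncated correlations

**Proposition 12.** *Let $\beta\ge\beta_c+\varepsilon$. For every $N$, every field $h\ge0$ on $\Lambda_N$ and all $x,y\in\Lambda_N$,*
$$
\langle\sigma_x;\sigma_y\rangle^+_{\Lambda_N,\beta,h}\le\exp(-\varepsilon^b|x-y|).
$$

*Proof.* By the GHS inequality we may take $h=0$. By symmetry we may assume that $y_1-x_1=|x-y|>0$.

We bound the probability in (4). Condition on the vertex set $\mathcal C$ of the cluster of $x$ in $\mathbf n_1$. Only the case $\mathfrak g\notin\mathcal C$ contributes. Then $\mathcal C$ is a connected subset of $\Lambda_N$, and it contains $y$ by parity. Let $D=\Gamma\setminus\mathcal C$. Conditionally on $\mathcal C$, the pair $(\mathbf n_1|_D,\mathbf n_2)$ has law $\mathbf P_D^\emptyset\otimes\mathbf P_\Gamma^\emptyset$.

*Construction of the subgraphs.* Choose $k\ge|x-y|/(4K+5)$ integers $c_j\in[x_1,y_1]$, spaced $4K+5$ apart. The layers $S_j=\{z:|z_1-c_j|\le2K+2\}$ are disjoint. Let $T_j$ be the image in $\Gamma$ of the graph $S_j\setminus\mathcal C$. We claim that there is an edge $e_j$ of $S_j$, joining $\mathcal C$ to a site $u_j\notin\mathcal C$, such that
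$$
\langle\sigma_{u_j}\rangle_{T_j}\ge\varepsilon^b.\tag{15}
$$

Fix $j$. The set $\mathcal C\cap\{z:|z_1-c_j|\le K\}$ is not empty. Let $v$ be a point of it with maximal second coordinate, and put
$$
w=(c_j,\ v_2+K+1,\ v_3,\dots,v_d).
$$
Let $\Sigma$ be a square with corner $w$, spanned by the positive second and third directions, and large enough to contain a site $w'\notin\Lambda_N$. By the choice of $v$, the plate $\Sigma+\Lambda_K$ lies in $S_j\setminus\mathcal C$. Proposition 10 gives
$$
G_{\Sigma+\Lambda_K,\beta}(w,w')\ge\varepsilon^b.
$$

Next let $B=w+\Lambda_{2K+2}\subset S_j$. Since $|v-w|\le K+1$, Lemma 6(ii) gives $G_{B,\beta_c}(w,v)\ge cK^{-2d(d-1)}$. Apply (2) at $\beta_c$, with $V=B$ and $S=B\setminus\mathcal C$. The sum has at most $CK^d$ terms. Hence some edge $e_j$ of $B$ joins $\mathcal C$ to a site $u_j\in B\setminus\mathcal C$ with
$$
G_{B\setminus\mathcal C,\beta}(u_j,w)\ge cK^{-2d(d-1)-d}.
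$$
Multiplying the last two bounds shows that $u_j$ and $w'$ have correlation at least $\varepsilon^b$ in a finite subgraph of $S_j\setminus\mathcal C$. Freezing the spins outside $\Lambda_N$ to $+1$ increases this correlation, and (15) follows. If $u_j\notin\Lambda_N$, then $u_j=\mathfrak g$ in $\Gamma$ and (15) is trivial.

*Connection to $\mathfrak g$.* Let $\lambda=\varepsilon^{2b}$, with $b$ as in (15). We may assume that $\lambda\le1-1/\cosh\beta_c$.

The edges $e_j$ are distinct and do not belong to $D$. Condition further on $(\mathbf n_1|_D,\mathbf n_2|_D)$, which determines $\mathcal N$, and on the parities of $\mathbf n_2$. The variables $\mathbf n_2(e_j)$ are then independent, and each one vanishes with probability at most $1/\cosh\beta\le1-\lambda$.

If $u_j\leftrightarrow\mathfrak g$ in $D$ and $\mathbf n_2(e_j)>0$, then $x\leftrightarrow\mathfrak g$. By Lemma 11, the conditional probability of $x\nleftrightarrow\mathfrak g$ given $\mathcal C$ is therefore at most
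$$
\mathbf E_D^\emptyset\otimes\mathbf E_\Gamma^\emptyset\big[(1-\lambda)^{\mathcal N}\big]\le(1-\lambda^2)^k\le\exp\Big(-\frac{\lambda^2|x-y|}{4K+5}\Big).
$$
Since $\lambda$ and $1/K$ are bounded below by powers of $\varepsilon$, the result follows from (4). ∎

### 4.3. Convergence of the density

The first bound below is obtained by interpolating with a boundary field, as in [6] and in the appendix of [8].

**Corollary 13.** *Let $\beta=\beta_c+\varepsilon$. For $n\ge1$ and $0<\eta\le\varepsilon/2$,*
$$
\theta_n(\beta)-\theta(\beta)\le Cn^{d-1}\exp(-\varepsilon^bn),\qquad\theta(\beta)-\theta(\beta-\eta)\le\eta\,\varepsilon^{-b}.
$$

*Proof.* Let $N>n$ and put a field $h$ on $\partial\Lambda_n$. As $h$ goes from $0$ to $\infty$, the magnetization at the origin goes from $\langle\sigma_0\rangle^+_{\Lambda_N}$ to $\theta_n$. Its derivative in $h$ is $\sum_{y\in\partial\Lambda_n}\langle\sigma_0;\sigma_y\rangle$. Each term is at most $\exp(-\varepsilon^bn)$ by Proposition 12. It is also at most four times the probability that $\sigma_y=-1$, hence at most $4e^{-2h}$. Bound it by the geometric mean of these two quantities, integrate over $h$, and let $N\to\infty$.

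For the second bound, the GHS inequality gives $\langle\sigma_0;\sigma_u\sigma_v\rangle\le\langle\sigma_0;\sigma_u\rangle+\langle\sigma_0;\sigma_v\rangle$. Hence
$$
\frac{d}{d\beta'}\langle\sigma_0\rangle^+_{\Lambda_N,\beta'}\le2d\sum_{u\in\Lambda_N}\langle\sigma_0;\sigma_u\rangle^+_{\Lambda_N,\beta'}.
$$
By Proposition 12 with $\varepsilon/2$, the right side is at most $\varepsilon^{-b}$ for $\beta'\ge\beta_c+\varepsilon/2$. Integrate and let $N\to\infty$. ∎

## 5. Proof of the theorems

*Proof of Theorem 1.* Let $N\to\infty$ in Proposition 12. The lower bound is Griffiths' inequality. Summing over $x$ gives at most $C\varepsilon^{-bd}$, so we may take $a=bd+1$. ∎

*Proof of Theorem 2.* The lower bound holds by monotonicity. For $k$ large, take $t=\lfloor(k/9)^{1/14}\rfloor$ and $\varepsilon=1/t$, so that $K\le k$. By Proposition 10, the two-point function of the slab at $\beta_c+\varepsilon$ is at least $\varepsilon^b$ between any two sites of its middle plane. Hence the slab has a spontaneous magnetization and $\beta_c(k)\le\beta_c+\varepsilon$. Small values of $k$ are absorbed in $C$, since every slab contains a copy of $\mathbb Z^2$. ∎

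*Proof of Theorem 3.* We take $a$ large enough that $M\ge10K$.

*Crossings.* The events of this step are increasing, so we may estimate them at $\beta_1$.

Let $\Delta\subset\Lambda_n$ be a translate of $\Lambda_M$, and fix a direction $i$. Choose a planar rectangle of renormalised sites, of length at most $3M/L$ in direction $i$ and of width at least $M/L$. Place it so that its end blocks lie beyond the two faces of $\Delta$ in direction $i$, while its boxes $B''$ stay within the range of $\Delta$ in all the other directions. By Proposition 9, a good crossing of this rectangle produces an open crossing of $\Delta$. By (13), the first condition of $\mathcal R(n,M)$ therefore fails with probability at most $Cn^{d+1}e^{-M/L}$. The same argument gives open crossings $\gamma_1,\dots,\gamma_d$ of $\Lambda_n$ in the $d$ directions.

For $i\ge2$, take also a square of renormalised sites in the directions $1$ and $i$, of side at least $n/L+2$, whose boxes $B''$ lie in $\Lambda_n$. Good crossings of this square in its two directions must meet. They produce a connected open subgraph $A_i$ of $\Lambda_n$ whose extent is at least $M$ in both directions $1$ and $i$. The $\gamma_i$ and $A_i$ all exist except with probability at most $Cne^{-n/L}$.

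*Uniqueness.* We explore layer by layer, as in [11, 27]. Fix $x,y\in\Lambda_n$ with $x_1=y_1=u$ and $u+M\le n$. Put $K'=2K+1$ and
$$
H_j=\{z\in\Lambda_{2n}:u\le z_1\le u+jK'\},\qquad0\le j\le M/K'.
$$
Let $E_j$ be the event that $x$ and $y$ are each connected in $H_j\cap\Lambda_n$ to the plane $\{z_1=u+jK'\}$, but are not connected to each other in $H_j$. These events decrease with $j$.

Condition on a configuration of $H_j$ which realises $E_j$. Let $x',y'\in\Lambda_n$ be points of that plane connected to $x$ and $y$ respectively. The new edges, those of $H_{j+1}$ which are not in $H_j$, dominate the free measure on the graph they form.

By Lemma 6(i), there is a site $x^*$ in the plane $\{z_1=u+jK'+K+1\}$ such that the neighbour of $x'$ in the positive first direction lies on a face of $x^*+\Lambda_K$, and has correlation at least $cK^{1-d}$ with $x^*$ in this box. Define $y^*$ in the same way. We can go from $x^*$ to $y^*$ by changing the last $d-1$ coordinates one at a time. As $d\ge3$, each move takes place in a square of that plane whose $K$-neighbourhood uses only new edges.

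By Proposition 10, the new edges thus connect $x'$ to $y'$ with probability at least $\varepsilon^b$. It follows that $\Phi[E_j]\le(1-\varepsilon^b)^j$.

Sum over $x$, $y$ and the $d$ directions. Except with probability at most $Cn^{2d}\exp(-\varepsilon^bM)$, any two open paths of $\Lambda_n$ crossing the same layer of width $M$ are connected in $\Lambda_{2n}$. On this event, every connected open subgraph of $\Lambda_n$ with extent at least $M$ in direction $i$ is connected to $\gamma_i$. The subgraphs $A_i$ then connect all the $\gamma_i$ together, and the second condition of $\mathcal R(n,M)$ holds.

Altogether, $\Phi[\mathcal R(n,M)^c]\le Cn^{2d}\exp(-\varepsilon^bM)$. For $a\ge b+1$, the assumption $M\ge\varepsilon^{-a}\log n$ absorbs the prefactor. ∎

*Proof of Theorem 4.* Let $\beta=\beta_c+\varepsilon$ and $\theta=\theta(\beta)$. Fix an integer $m=m(d)$, and put $r=t^m$ and $\eta=t^{-m}$. We choose $m$ to exceed the exponent of Theorem 3 by at least one. By (6) and Corollary 13, we can also arrange that
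$$
\theta_r\le(1+\varepsilon)\theta,\qquad\theta(\beta-\eta)\ge(1-\varepsilon)\theta.\tag{16}
$$

*Deviations from above.* A site of $\Lambda_n$ connected to $\partial\Lambda_{2n}$ is $r$-long. Lemma 5, with $R=r$ and $u=\delta\theta/2$, gives
$$
\Phi[\mathcal W(n,\delta)^c]\le2(3r)^d\exp\big(-c\,\delta^2\theta^2(n/r)^d\big).
$$
By (6), this is at most $\exp(-\varepsilon^an^d)$ if $a$ is large and $n\ge\varepsilon^{-a}$.

*The density under free boundary conditions.* Put $s=t^{m+2}$ and $R=2t^{2m+6}$. Apply Corollary 8 to a cube $\Lambda$ of side $R/2$, with $\beta_0=\beta-\eta$ and $\mu=(1-\varepsilon)\theta$. The relative error is at most $Ct^{-2}$, so we obtain a cube $Q$ of side $s$ with
$$
\bar G_{\Lambda,\beta}(Q)\ge(1-3\varepsilon)\theta^2.
$$
The pairs $x,y\in Q$ with $|x-y|\le2r$ form a proportion at most $(5r/s)^d\le\varepsilon\theta^2$. For the other pairs, $x\leftrightarrow y$ forces both sites to be $r$-long, and the boxes $x+\Lambda_r$ and $y+\Lambda_r$ are disjoint. Hence
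$$
G_\Lambda(x,y)\le G_{x+\Lambda_R}(x,y)\le\theta_{r,R}\,\theta_r.
$$
Together with (16), this yields
$$
\theta_{r,R}\ge(1-5\varepsilon)\theta.\tag{17}
$$

*Deviations from below.* We now renormalise as in [27]. Let $\ell=t^{2m+8}$ and $\ell'=3\ell+1$, and set $Q(z)=(2\ell+1)z+\Lambda_\ell$. Call $z$ *fine* if both of the following hold:

- the translate of $\mathcal R(\ell',r)$ by $(2\ell+1)z$ occurs;
- the block $Q(z)$ contains at least $(1-\delta/2)\theta|\Lambda_\ell|$ sites which are $r$-long.

This event depends only on the edges of $(2\ell+1)z+\Lambda_{2\ell'}$. By Theorem 3, Lemma 5 and (17), it has probability at least $1-\varepsilon$ given any configuration outside this box. If $z$ and $z'$ are fine neighbours, then all the $r$-long sites of $Q(z)\cup Q(z')$ belong to one cluster.

We use two standard results. By [25], a $\{0,1\}$-valued field in which each site equals $1$ with probability at least $1-\varepsilon$, given all sites beyond a fixed distance, dominates a Bernoulli field whose parameter tends to $1$ as $\varepsilon\to0$. By [12], for Bernoulli site percolation with parameter close enough to $1$, depending on $\delta$, a cube of large side $k$ contains a cluster of at least $(1-\delta/4)k^d$ sites, except with probability at most $\exp(-c(\delta)k^{d-1})$.

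Apply these results to the sites $z$ with $Q(z)\subset\Lambda_n$. They form a cube of side $k\ge n/(2\ell)$, and their blocks cover a proportion at least $1-\delta/4$ of $\Lambda_n$. Except with probability at most $\exp(-c(\delta)k^{d-1})$, some cluster of $\Lambda_{2n}$ therefore has at least
$$
(1-\delta/4)^2(1-\delta/2)\,\theta|\Lambda_n|\ge(1-\delta)\theta|\Lambda_n|
$$
sites in $\Lambda_n$. Since $\ell$ is a power of $t$, the theorem follows for $a$ large. ∎

## Appendix A

*Proof of Lemma 6.* By monotonicity we may take $\beta=\beta_c$. For $S=\Lambda_k$, the sum in (7) has $2d(2k+1)^{d-1}$ terms. Hence some $u\in\partial\Lambda_k$ satisfies $G_{\Lambda_k}(0,u)\ge ck^{1-d}$. The symmetries of the box move $u$ to any prescribed face, which proves (i).

Let $\mathbf e$ be the first basis vector and let $j\ge1$. Take $u$ as in (i) for the box $\Lambda_j$, with $u_1=j$. The reflection in the plane $\{z_1=j\}$ fixes $u$ and maps $0$ to $2j\mathbf e$. Therefore
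$$
G_{\Lambda_j\cup(2j\mathbf e+\Lambda_j)}(0,2j\mathbf e)\ge G_{\Lambda_j}(0,u)^2\ge cj^{2-2d}.
$$
An odd displacement costs an additional factor $\tanh\beta_c$. Now go from $0$ to $x\in\Lambda_k$ one coordinate at a time. Each of the $d$ moves uses boxes of radius at most $k/2$ centred in $\Lambda_k$, hence contained in $\Lambda_{2k}$. Multiplying the $d$ bounds proves (ii). ∎
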